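\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Ra}{\operatorname{Ra}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title[Global stability of Couette flow]{On the global stability threshold of Couette flow between rotating cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Navier--Stokes equations between two rotating cylinders. We compare the Reynolds number at which Couette flow ceases to attract all disturbances with the critical value of Taylor's linear theory, and prove that the two are equal for an open set of radius ratios and rotation ratios. The disturbances are three-dimensional Leray--Hopf solutions of any size and any axial period. The energy method does not reach Taylor's value for any of these flows. As a consequence, slightly above the threshold and at a critical period, every weak solution converges to Couette flow or to a Taylor vortex flow. For axisymmetric disturbances we obtain the equality for all Rayleigh-unstable flows with nearly equal angular velocities.
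\end{abstract}

\maketitle

\section{Introduction}

{\bf Throughout, the cylinders have radii $r_1<r_2$ and angular velocities $\Omega_1>0$ and $\Omega_2$. The ratios $\eta=r_1/r_2$ and $\mu=\Omega_2/\Omega_1$ satisfy $0<\mu<\eta^2$. The gap $r_2-r_1$ and the viscosity are equal to one.}

Couette flow is the stationary solution $r\Omega(r)e_\varphi$ of the Navier--Stokes equations, where $\Omega(r)=A+Br^{-2}$ and $\Omega(r_j)=\Omega_j$. The condition $\mu<\eta^2$ is Rayleigh's criterion for inviscid instability. With $\bar r=(r_1+r_2)/2$, the curvature, the Reynolds number and the rotation number are
\begin{equation}\label{eq:param}
\delta=\frac1{\bar r},\qquad R=\frac{2B}{\bar r^2},\qquad
\rho=\frac{2\Omega(\bar r)}{R}=1-\frac{(\eta^2-\mu)(1+\eta)^2}{4\eta^2(1-\mu)}\in(0,1).
\end{equation}
We think of $\eta$ and $\mu$ as fixed, so that $R$ is proportional to $\Omega_1$.

We use the coordinates $x=r-\bar r\in I=(-\frac12,\frac12)$, $y=\bar r(\varphi-\Omega(\bar r)t)$ and $z$, and put $h=1+\delta x$. A disturbance $u=u_1e_r+u_2e_\varphi+u_3e_z$ satisfies
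\begin{equation}\label{eq:NS}
\partial_tu-\Delta u+R\mathcal Mu+(u\cdot\nabla)u+\nabla\pi=0,\qquad
\operatorname{div}u=0,\qquad u|_{x=\pm1/2}=0,
\end{equation}
where
\begin{equation}\label{eq:M}
\mathcal Mu=U\partial_yu-\big(\Lambda u_2,(1-\rho)u_1,0\big),\qquad
U=\frac{h^{-2}-1}{2\delta},\qquad \Lambda=\rho-1+h^{-2}.
\end{equation}
Here $\partial_y$ acts on the components. Both $u$ and $\pi$ are periodic in $z$, with an arbitrary period $L$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm on a period cell, normalized so that the cell has volume one.

By a \emph{solution} we mean a Leray--Hopf solution. This is a weak solution, weakly continuous in $L^2$ and locally square integrable in time with values in $H^1$, such that
\begin{equation}\label{eq:energy}
\tfrac12\|u(t)\|^2+\int_s^t\big(\|\nabla u\|^2+R\langle\mathcal Mu,u\rangle\big)\,dt'\le\tfrac12\|u(s)\|^2
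\end{equation}
for $s=0$ and almost every $s>0$, and all $t\ge s$. Couette flow is called \emph{globally stable} if, for every $L$, it is Lyapunov stable in $L^2$ and every solution tends to zero in $L^2$.

Global stability is not known to be monotone in $R$. We therefore define two global thresholds,
\begin{align*}
\underline R_G&=\inf\{R>0:\ \text{Couette flow is not globally stable}\},\\
\overline R_G&=\sup\{R>0:\ \text{Couette flow is globally stable}\}.
\end{align*}
Three further thresholds are given by linear problems.
\begin{itemize}
\item The energy threshold $R_E$ is the largest $R$ such that $\|\nabla u\|^2+R\langle\mathcal Mu,u\rangle\ge0$ for all $L$ and all divergence free $u$ vanishing on the walls.
\item The linear threshold $R_L$ is the infimum of the $R$ for which the linearization of \eqref{eq:NS} has an exponentially growing mode for some $L$.
\item Taylor's value $R_T$ \cite{Ta} is the smallest $R>0$ for which the linearization has a non-zero stationary axisymmetric solution $f(x)e^{i\beta z}$ for some $\beta>0$. Such a $\beta$ is called \emph{critical}. The minimum exists by a theorem of Yudovich \cite{Yu1}.
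\end{itemize}
The following relations are essentially classical.

\begin{proposition}\label{prop:general}
Couette flow is linearly and nonlinearly unstable to axisymmetric disturbances for every $R>R_T$. Moreover,
\[
R_E\le\underline R_G\le R_L\le R_T,\qquad \overline R_G\le R_T,\qquad R_E<R_T .
\]
\end{proposition}

The question is what happens between $R_E$ and $R_T$: can a large disturbance survive before Taylor's instability sets in? It goes back to Serrin \cite{Se}, who applied the energy method to this flow, and is treated at length in Joseph's book \cite{Jo}. The answer depends on the parameters, since subcritical transition is observed for counter-rotating cylinders \cite{Co}.

Let us recall what is known. Busse \cite{Bu1,Bu2} found that the energy and linear thresholds agree in the flat model $\delta=0$ at the single value $\rho=\frac12$. Joseph and Munson \cite{JoMu} found that they can be numerically close for narrow gaps. By Proposition~\ref{prop:general} they never agree for actual cylinders. Weighted energies go further for axisymmetric disturbances of restricted size \cite{JoHu}, and generalized energies have been constructed in the small-gap limit \cite{KavW}. The bifurcation of Taylor vortices at $R_T$ is described in \cite{Ve,Yu1,KiSo,ChIo}, and the small-gap regime has recently been revisited in \cite{BGIY}. These bifurcation results concern small solutions.

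For disturbances of arbitrary size, a computational construction of non-quadratic Lyapunov functions was proposed in \cite{GoCh}. It was tested in \cite{Hu} on streamwise independent disturbances of a fully periodic flat model of rotating Couette flow. In \cite{FGC,DCG} it was used to pass the energy threshold for two-dimensional channel flows of prescribed period. To our knowledge, $\underline R_G$ has not been determined for any pair of cylinders in the range considered here.

We determine it under the following condition, in which $\epsilon_0>0$ is a sufficiently small absolute constant.

\begin{assumption}\label{ass:main}
We have $1-\eta\le\epsilon_0$ and $|\mu-\eta^4|\le\epsilon_0(1-\eta)$.
\end{assumption}

By \eqref{eq:param}, this gives $\delta+|\rho-\frac12|\le C\epsilon_0$. Our main result is the following.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:main}, Couette flow is globally stable if and only if $R\le R_T$. In particular,
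\[
R_E<\underline R_G=\overline R_G=R_L=R_T .
\]
\end{theorem}

Thus for $R\le R_T$ there is no other stationary, travelling or time-periodic flow of any axial period. The theorem follows from Proposition~\ref{prop:general} and from estimates which are uniform in the size of the domain.

\begin{theorem}\label{thm:rates}
There are absolute constants $c,C>0$ such that, under Assumption~\ref{ass:main}, every solution of every period satisfies, for $t>0$,
\begin{align}
\|u(t)\|^2&\le Ce^{-c(R_T-R)t}\|u(0)\|^2&&\text{if }R\le R_T,\label{eq:rate1}\\
\|u(t)\|^2&\le C\big(e^{-ct}\|u(0)\|^2+t^{-1}+(R-R_T)_+\big)&&\text{if }R\le R_T+c.\label{eq:rate2}
\end{align}
\end{theorem}

The second estimate turns the local bifurcation picture into a description of all solutions.

\begin{corollary}\label{cor:vortices}
Suppose that Assumption~\ref{ass:main} holds and that $L=2\pi/\beta_c$, with $\beta_c$ critical. If $R-R_T$ is positive and small enough, depending on $\eta$ and $\mu$, then \eqref{eq:NS} has a non-zero stationary axisymmetric solution $u_R$, the Taylor vortex flow. Every solution converges in $L^2$ either to $0$ or to an axial translate of $u_R$.
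\end{corollary}

Finally, for axisymmetric disturbances no condition on $\rho$ is needed.

\begin{theorem}\label{thm:axi}
There is $\epsilon_1>0$ with the following property. If $1-\epsilon_1\le\mu<\eta^2$, then Couette flow is globally stable in the class of axisymmetric solutions if and only if $R\le R_T$.
\end{theorem}

\begin{remark}
The results are global in the disturbance but perturbative in $\eta$ and $\mu$. We do not compute $\epsilon_0$ or $\epsilon_1$. Wide gaps, and the case of an outer cylinder at rest, remain open.
\end{remark}

The proof has two parts. In Section~\ref{sec:lin} we add a small quadratic term to the energy, so that the linearized flow dissipates it up to $R_T$. In Section~\ref{sec:nonlin} we control the nonlinear errors which this term creates. The critical modes distort the mean flow, and the distortion is dissipated. We show that, locally in space and time, this dissipation controls the fourth power of a small critical amplitude and the square of a large one. After the correction is replaced by a bounded function of the amplitudes, all errors can be absorbed.

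The stabilizing role of the mean flow is due to Stuart \cite{St}. A quadratic correction coupling two modes and a mean flow test field both appear in the Lyapunov functions of \cite{DCG}. An absorption argument of the same type identifies the local and global critical fields of the Ginzburg--Landau functional in \cite[Section 2.3]{FoHe}. Here the localization and the bounded correction make the argument independent of the size of the domain. They also allow it to work at $R_T$ itself, where there is no spectral gap.

\section{The linear problem}\label{sec:lin}

\subsection{Notation}
In order to prove Theorem~\ref{thm:axi} at the same time, we introduce one more parameter $\gamma$. We consider
\begin{equation}\label{eq:NSg}
\partial_tu-\Delta u+R\mathcal Mu+(u\cdot\nabla)u+\nabla\pi=\gamma h^{-1}u_2^2\,e_r ,
\end{equation}
where now $\Lambda=\rho-1+h^{-2}+\gamma U$ in \eqref{eq:M}. For \eqref{eq:NSg}, the term $\gamma\int_s^t\langle h^{-1}u_2^2,u_1\rangle\,dt'$ is added to the right side of \eqref{eq:energy}. Put
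\[
p=(\delta,\rho,\gamma),\qquad p_0=(0,\tfrac12,0),\qquad\epsilon=|p-p_0| .
\]
The coefficients are smooth at $p_0$, where $U=-x$. We assume that $\epsilon$ is small and that $0\le R\le2R_0$, with $R_0$ defined below. The constants $c,C>0$ do not depend on $p$, $R$, $L$, the wave vector or the solution.

Let $(\cdot,\cdot)_I$ and $|\cdot|_I$ be the product and norm of $L^2(I,h\,dx)$, the product being linear in the first argument. We write $X=(y,z)$, and $k=(\alpha,\beta)$ for the dual variable. The field $f(x)e^{ik\cdot X}$ is divergence free and vanishes on the walls when $f$ belongs to
\[
V_k=\{f\in H^1_0(I;\mathbb C^3):\ (hf_1)'+i\alpha f_2+i\beta hf_3=0\}.
\]
For $\beta\ne0$ we identify $V_k$ with $H^2_0\times H^1_0$ through $(f_1,f_2)$. With $f^\perp=(-f_2,f_1,0)$, the linear part of \eqref{eq:NSg} is given on $V_k$ by the form $\ell_{R,k}=d_k+Rm_k$, where
\begin{align*}
d_k(f,g)&=(f',g')_I+\beta^2(f,g)_I+\big(h^{-2}(i\alpha f+\delta f^\perp),\,i\alpha g+\delta g^\perp\big)_I,\\
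m_k(f,g)&=\big(i\alpha Uf-(\Lambda f_2,(1-\rho)f_1,0),\,g\big)_I .
\end{align*}
Advection does not contribute to $\re m_k(f,f)$, so $|\re m_k(f,f)|\le C|f|_I^2$ for all $k$.

\subsection{The flat model}
In this subsection $p=p_0$, and norms are those of $L^2(I)$. For $s>0$, $f_1\in H^2_0$ and $\theta\in H^1_0$, put
\[
P_2(f_1)=\|f_1''\|^2+2s\|f_1'\|^2+s^2\|f_1\|^2,\qquad P_1(\theta)=\|\theta'\|^2+s\|\theta\|^2,
\]
and
\begin{equation}\label{eq:Ra}
\Ra(s)=\min_{f_1,\theta}\frac{P_2(f_1)P_1(\theta)}{s\,|(f_1,\theta)_I|^2},\qquad
\Ra_c=\inf_{s>0}\Ra(s),\qquad R_0=2\sqrt{\Ra_c}.
\end{equation}
The continuous function $\Ra$ is the neutral curve of convection between rigid plates. Let
\[
\Sigma=\{\beta>0:\Ra(\beta^2)=\Ra_c\},\qquad\mathcal C=\{0\}\times(\Sigma\cup-\Sigma).
\]
We will not need to know that $\Sigma$ is a single point. On $V_k$ we set
\[
D_k(f)=\|f'\|^2+|k|^2\|f\|^2,\qquad Q_k(f)=D_k(f)-R_0\re(f_2,f_1)_I=\re\ell_{R_0,k}(f,f).
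\]
Part (ii) of the next lemma is a quantitative form of a result of Busse \cite{Bu2}. We include an elementary proof.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item[(i)] We have $\Ra_c<1751$, and $\Sigma$ is a non-empty compact subset of $(\sqrt5,\sqrt{18})$.
\item[(ii)] For $k\ne0$, $Q_k\ge c\,\alpha^2|k|^{-2}D_k$.
\item[(iii)] For every neighbourhood $\mathcal N$ of $\mathcal C$ there is $c_{\mathcal N}>0$ such that $Q_k\ge c_{\mathcal N}D_k$ for all $k\notin\mathcal N$.
\item[(iv)] For $k\in\mathcal C$, the kernel of $Q_k$ has dimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\theta=\frac14-x^2$ and $f_1=\theta^2$, the quotient in \eqref{eq:Ra} is
\[
\tfrac{28}{27}(504+24s+s^2)(10+s)/s .
\]
At $s=10$ this is less than $1751$.

The first eigenvalue of the clamped beam on $I$ is $t_0^4$, where $t_0>3\pi/2$ is the first positive root of $\cos t\cosh t=1$. Hence $\|f_1''\|^2\ge493\|f_1\|^2$, and
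\[
\Ra(s)\ge(493+2\pi^2s+s^2)(1+\pi^2/s).
\]
The right side is convex. It exceeds $1800$ at $s=5$ and at $s=18$, and is below $1751$ at $s=10$. It therefore exceeds $1800$ outside $(5,18)$. It also tends to infinity as $s\to0$ or $s\to\infty$.

(ii) Write $k=\sqrt s(\cos\vartheta,\sin\vartheta)$. Every $f\in V_k$ has the form
\[
(f_2,f_3)=is^{-1/2}f_1'\,(\cos\vartheta,\sin\vartheta)+\theta\,(\sin\vartheta,-\cos\vartheta),
\]
and then $D_k(f)=P_2(f_1)/s+P_1(\theta)$. Split $f_1=f_e+f_o$ and $\theta=\theta_e+\theta_o$ into even and odd parts. Put $p_e^2=P_2(f_e)/s$ and $t_e^2=P_1(\theta_e)$, and define $p_o,t_o$ likewise. Then $D_k=p_e^2+p_o^2+t_e^2+t_o^2$. An integration by parts gives $|(f_1',f_1)_I|\le2\|f_e'\|\,\|f_o\|$.

The functions $f_o$, $\theta_o$ and $f_e'$ are odd and vanish at the walls, so their Poincar\'e constant is $4\pi^2$. With $\kappa_s=4\pi^2+s$ we get
\[
\|f_o\|\le s^{1/2}\kappa_s^{-1}p_o,\qquad\|\theta_o\|\le\kappa_s^{-1/2}t_o,\qquad s^{-1/2}\|f_e'\|\le\kappa_s^{-1/2}p_e .
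\]
Since $\kappa_s^3/s\ge108\pi^4>6\cdot1751$, we have $R_0s^{1/2}\kappa_s^{-3/2}\le2\tau$ with $\tau=6^{-1/2}$. Also $R_0|(\theta_e,f_e)_I|\le2p_et_e$ by \eqref{eq:Ra}. Therefore
\begin{align*}
Q_k&\ge D_k-2|\sin\vartheta|p_et_e-2\tau p_ot_o-4\tau|\cos\vartheta|p_ep_o\\
&=(t_e-|\sin\vartheta|p_e)^2+(t_o-\tau p_o)^2\\
&\qquad+\big[p_e^2\cos^2\vartheta-4\tau|\cos\vartheta|p_ep_o+(1-\tau^2)p_o^2\big].
\end{align*}
The bracket is positive definite in $(|\cos\vartheta|p_e,p_o)$, because $5\tau^2<1$. This gives (ii).

(iii) Using \eqref{eq:Ra} for the whole term $(\theta,f_1)_I$, we also obtain
\[
Q_k\ge\big(1-\sqrt{\Ra_c/\Ra(s)}-2\tau|\cos\vartheta|\big)D_k .
\]
Suppose that $\inf Q_k/D_k\to0$ along a sequence of non-zero $k$. Then $\cos\vartheta\to0$ by (ii), and hence $\Ra(s)\to\Ra_c$. So $k$ approaches $\mathcal C$. For $k=0$ we have $f_1=0$ and $Q_0=D_0$.

(iv) A minimizer in \eqref{eq:Ra}, with its two components suitably rescaled, lies in the kernel. Conversely, every non-zero element of the kernel is a minimizer. If the kernel had dimension two or more, it would contain such an element with $\theta\perp\cos\pi x$. For $5<s<18$, its quotient would be at least $616\,(1+4\pi^2/18)>1800$, contradicting (i).
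\end{proof}

\subsection{Neutral modes}
Let $\mathcal D=-\partial_xh^{-1}\partial_xh+\beta^2$. After eliminating the pressure and $f_3$, an axisymmetric mode $e^{\sigma t+i\beta z}f(x)$ of the linearized equation is a solution $(f_1,f_2)\in H^2_0\times H^1_0$ of
\begin{equation}\label{eq:ode}
(\mathcal D+\sigma)\mathcal Df_1=R\beta^2\Lambda f_2,\qquad(\mathcal D+\sigma)f_2=R(1-\rho)f_1 .
\end{equation}
The adjoint system is obtained by exchanging $\Lambda$ and $1-\rho$.

\begin{lemma}\label{lem:modes}
There is a finite union $\mathcal J$ of open intervals, with $\Sigma\subset\mathcal J$ and $\overline{\mathcal J}\subset(\sqrt5,\sqrt{18})$, such that the following holds for small $\epsilon$. For $|\beta|\in\overline{\mathcal J}$ there are $R(\beta)>0$ and $e,e^*\in V_{(0,\beta)}$ with
\begin{equation}\label{eq:null}
\ell_{R(\beta),(0,\beta)}(e,\cdot)=0,\qquad\ell_{R(\beta),(0,\beta)}(\cdot,e^*)=0,\qquad|e|_I=(e,e^*)_I=1 .
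\end{equation}
The number $R(\beta)$ and the pairs $(e_1,e_2),(e_1^*,e_2^*)\in H^4\times H^2$ are real, even in $\beta$, and smooth in $(\beta,p)$. At $p_0$ we have $e^*=e$ and $R(\beta)\ge R_0$, with equality on $\Sigma$. Finally, there is a fixed odd function $\phi\in C_0^\infty(I)$ such that
\begin{equation}\label{eq:stress}
\int_I\phi'e_1e_2\,h\,dx\ge c .
\end{equation}
\end{lemma}

\begin{proof}
For $\sigma=0$, the system \eqref{eq:ode} and its adjoint read $f=RKf$ and $f=RK^*f$. Here $K$ and $K^*$ are real compact operators on $(H^4\cap H^2_0)\times(H^2\cap H^1_0)$. They depend smoothly on $(\beta,p)$ and are adjoint to each other for $d_{(0,\beta)}$.

At $p_0$ we have $K=K^*$ and $Q_{(0,\beta)}(f)=d_{(0,\beta)}((1-R_0K)f,f)$. By Lemma~\ref{lem:flat}, $K\le1/R_0$, and $1/R_0$ is a simple eigenvalue when $\beta\in\Sigma$. Perturbation theory for a simple eigenvalue and the compactness of $\Sigma$ give all the claims except \eqref{eq:stress}.

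At $p_0$ and for $\beta\in\Sigma$, we have $\int e_1e_2\,dx=D_{(0,\beta)}(e)/R_0\ge c$, and $e_1e_2$ is bounded in $H^1_0$. Choose $\phi$ close to the function $x$ in $L^2(I)$. Then $\int\phi'e_1e_2\,dx=-\int\phi\,(e_1e_2)'dx$ is close to $\int e_1e_2\,dx$. After shrinking $\mathcal J$, \eqref{eq:stress} follows by continuity.
\end{proof}

For $k=(\alpha,\beta)$, let $e(k)$ and $e^*(k)$ be the elements of $V_k$ whose first two components are those in Lemma~\ref{lem:modes}. Write
\[
e^*(k)=e(k)+\epsilon\,g(k).
\]
For $|\alpha|\le1$, the functions $e(k)$, $g(k)$ and all their $k$-derivatives are bounded in $H^2(I)$, uniformly in $p$. Moreover $e(-k)=\overline{e(k)}$ and $g(-k)=\overline{g(k)}$.

\subsection{The corrected form}
Let $\chi(k)$ be an even smooth cut-off with $0\le\chi\le1$. We define
\begin{align*}
\Pi_kf&=\chi\,(f,e)_I\,e,\\
S_kf&=\epsilon\chi^2\big((f,e)_I\,g+(f,g)_I\,e\big),\\
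q_{R,k}(f)&=\re\ell_{R,k}(f,f+S_kf).
\end{align*}
Since $e,g\in H^2$, an integration by parts gives $|\ell_{R,k}(f,S_kf)|\le C\epsilon|f|_I^2$.

\begin{proposition}\label{prop:linear}
After shrinking $\mathcal J$, one can choose $\chi$, independent of $p$ and supported in $\{|\alpha|<1,\ |\beta|\in\mathcal J\}$, such that the following holds for small $\epsilon$. Let $R_*=\min_{\overline{\mathcal J}}R(\beta)$, so that $R_*=R_0+O(\epsilon)$. For all $k\in\mathbb R^2$ and $f\in V_k$,
\begin{equation}\label{eq:coercive}
q_{R,k}(f)\ge c\,|f-\Pi_kf|_I^2+c\,(R_*-R)_+|f|_I^2-C(R-R_*)_+|f|_I^2 .
\end{equation}
If $q_{R_*,k}(f)=0$ and $f\ne0$, then $\alpha=0$, $|\beta|\in\mathcal J$ and $f\in\mathbb Ce(k)$. Furthermore, $R_*$ is the smallest $R>0$ at which a stationary axisymmetric mode exists.
\end{proposition}

\begin{proof}
{\it Wave vectors near $\mathcal C$.} We first take $\chi=1$ and $R=R(\beta)$. Let $\nu(k,p)$ be the lowest eigenvalue of $q_{R(\beta),k}$ relative to $(\cdot,\cdot)_I$. On the fixed space $H^2_0\times H^1_0$, both forms depend smoothly on $(k,p)$. On $\mathcal C\times\{p_0\}$ the first form is $Q_k$, so $\nu=0$ is simple there by Lemma~\ref{lem:flat}. Hence, near this compact set, $\nu$ is simple and smooth, and the rest of the spectrum lies above a positive constant.

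When $\alpha=0$ we have $(1+S_k)e=e^*$. By \eqref{eq:null}, $e$ is then in the kernel of $q_{R(\beta),k}$. Thus $\nu=0$ for $\alpha=0$.

Complex conjugation of $(f_1,f_2)$ fixes $e$ and $g$, and exchanges the forms for $\alpha$ and $-\alpha$. Thus $\nu$ is even in $\alpha$. Lemma~\ref{lem:flat}(ii) gives $\partial_\alpha^2\nu\ge c$ on $\mathcal C\times\{p_0\}$, and by continuity this persists nearby with a smaller $c$. Therefore $\nu\ge c\alpha^2$ on a set $\mathcal O=\{|\alpha|<\alpha_0,\ |\beta|\in\mathcal J\}$, once $\alpha_0<1$, $\mathcal J$ and $\epsilon$ are small enough.

The spectral projection for $\nu$ differs from $(\cdot,e)_Ie$ by $O(|\alpha|)$. So for $k\in\mathcal O$,
\begin{equation}\label{eq:near}
q_{R(\beta),k}(f)\ge c\big(\alpha^2|f|_I^2+|f-(f,e)_Ie|_I^2\big).
\end{equation}
We now fix $\chi\in C_0^\infty(\mathcal O)$ equal to one near $\mathcal C$. Then \eqref{eq:near} holds wherever $\chi(k)=1$.

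{\it The other wave vectors.} If $f\in V_k$, then $\tilde f=(hf_1,f_2,hf_3)$ belongs to the corresponding space of the flat model. By Poincar\'e's inequality, uniformly in $k$,
\[
|q_{R_*,k}(f)-Q_k(\tilde f)|\le C\epsilon D_k(\tilde f).
\]
Where $\chi(k)<1$, Lemma~\ref{lem:flat}(iii) therefore gives $q_{R_*,k}(f)\ge c|f|_I^2$.

{\it Dependence on $R$.} For every $k$ we have found $R'\in[R_*,2R_0]$ with $q_{R',k}(f)\ge c|f-\Pi_kf|_I^2$. Also $q_{0,k}(f)\ge c|f|_I^2$. For $R\le R_*$, \eqref{eq:coercive} follows from
\[
q_{R,k}=\frac R{R'}\,q_{R',k}+\Big(1-\frac R{R'}\Big)q_{0,k}.
\]
The same identity and \eqref{eq:near} give the assertion about $q_{R_*,k}(f)=0$. For $R>R_*$ we use $|\partial_Rq_{R,k}(f)|\le C|f|_I^2$.

A stationary mode satisfies $q_{R,k}(f)=0$, so there is none for $R<R_*$. There is one at $R_*$ by \eqref{eq:null}.
\end{proof}

In particular $R_*=R_T$ when $\gamma=0$. We also record that the band
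\[
\mathcal B=\{k:\sqrt5<|\beta|<\sqrt{18}\},
\]
which contains the support of $\chi$, has no resonant triads:
\begin{equation}\label{eq:triad}
(\mathcal B+\mathcal B)\cap\mathcal B=\emptyset .
\end{equation}
Indeed, $2\sqrt5>\sqrt{18}$ and $\sqrt{18}-\sqrt5<\sqrt5$.

\section{The analysis of the global threshold}\label{sec:nonlin}

In this section $u$ is a solution of \eqref{eq:NSg}. {\bf When $\gamma\ne0$, we assume in addition that $|u_2|\le2R_0$.} We regard $u$ as a periodic function of $X\in\mathbb R^2$ with Fourier coefficients $\hat u_k\in V_k$. The mean over $X$ is denoted by $\langle\cdot\rangle$. Let $\Pi$ be the Fourier multiplier with symbol $\Pi_k$, and put
\[
v=\Pi u,\qquad w=u-v .
\]
We define real trigonometric polynomials $a,b,a_0,b_0$ in $X$ by
\[
\hat a_k=\chi(\hat u_k,e)_I,\quad\hat b_k=\chi(\hat u_k,g)_I,\quad
\hat a_{0,k}=\chi\ell_{R,k}(\hat u_k,e),\quad\hat b_{0,k}=\chi\ell_{R,k}(\hat u_k,g).
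\]
By Parseval's identity,
\begin{equation}\label{eq:q}
q(u):=\sum_kq_{R,k}(\hat u_k)=\|\nabla u\|^2+R\langle\mathcal Mu,u\rangle+\epsilon\langle ab_0+ba_0\rangle .
\end{equation}
Testing \eqref{eq:NSg} against $e(k)e^{ik\cdot X}$ and $g(k)e^{ik\cdot X}$ gives
\begin{equation}\label{eq:ab}
\partial_ta=-a_0+a_1,\qquad\partial_tb=-b_0+b_1,
\end{equation}
where $a_1$ and $b_1$ collect the quadratic terms.

\subsection{Localization estimates}
Let $\psi\ne0$ be a real even Schwartz function on $\mathbb R^2$ with spectrum in $|k|\le\frac12$. Let $\omega_1$ be the multiple of $(1+|X|^2)^{-2}*\psi^2$ with integral one. It is comparable to $(1+|X|)^{-4}$, each of its derivatives is bounded by a multiple of $\omega_1$, and its spectrum lies in $|k|\le1$. For a constant $\kappa\in(0,1]$, to be fixed in the next lemma, put $\omega(X)=\kappa^2\omega_1(\kappa X)$. We have $\omega*\omega\le C\omega$.

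We measure $u$ and $w$ locally by $N(X,t)\ge0$ and $M(X,t)\ge0$, where
\[
N^2=\omega*|u|_I^2,\qquad M^2=\omega*|w|_I^2 .
\]
For integers $j\ge1$ we put
\[
Y_j(X)=\int_j^{j+1}N^2\,dt,\qquad Z_j(X)=\int_{j-1}^{j+2}M^2\,dt .
\]
The following lemma says that the dissipated part $w$ controls the whole disturbance.

\begin{lemma}\label{lem:observe}
For a suitable fixed $\kappa$ and small $\epsilon$, we have at every point $X$
\begin{equation}\label{eq:observe}
Y_j\le C\big(\sqrt{Z_j}+Z_j\big).
\end{equation}
\end{lemma}

\begin{proof}
By translation we may take $X=0$. The constants in this proof are independent of $\kappa$. Since $\Pi_kf$ is a multiple of $e(k)$, \eqref{eq:stress} and Young's inequality give
\[
\re\int_I\phi'f_1\overline{f_2}\,h\,dx\ge c|f|_I^2-C|f-\Pi_kf|_I^2
\]
for all $f\in L^2(I)^3$ and all $k$. We apply this, by Plancherel's theorem on $\mathbb R^2$, to $\sqrt\omega\,u$.

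We have $(1-\Pi)(\sqrt\omega\,u)=\sqrt\omega\,w+[\sqrt\omega,\Pi]u$. The convolution kernel of $\Pi$ decays rapidly, uniformly in $p$, and
\[
\big|\sqrt{\omega(X)}-\sqrt{\omega(X')}\big|\le C\kappa(1+|X-X'|)^3\sqrt{\omega(X')}.
\]
Hence the $L^2(\mathbb R^2\times I)$ norm of the commutator term is at most $C\kappa N$. It follows that
\begin{equation}\label{eq:lowerstress}
\mathcal R(t):=\int_{\mathbb R^2}\int_I\omega\,\phi'u_1u_2\,h\,dx\,dX\ge(c-C\kappa^2)N^2-CM^2 .
\end{equation}

Let $\Phi\in C_0^\infty(I)$ be the primitive of the odd function $\phi$. Let $\Theta\in C_0^\infty(j-1,j+2)$ be the translate of a fixed non-negative cut-off, with $\Theta=1$ on $[j,j+1]$. The field
\[
\zeta=\Theta(t)\big(-h^{-1}\Phi\,\partial_y\omega,\ \phi\,\omega,\ 0\big)
\]
is divergence free and vanishes near the walls. Its periodization is an admissible test field. After unfolding, we obtain
\begin{multline}\label{eq:tested}
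\iint\big(u,-\partial_t\zeta-\Delta\zeta+R\mathcal M^*\zeta\big)_I\,dX\,dt\\
=\iint\Big[\big(u,(u\cdot\nabla)\zeta\big)_I+\gamma(h^{-1}u_2^2,\zeta_1)_I\Big]dX\,dt ,
\end{multline}
with $X$ integrated over $\mathbb R^2$.

The spectrum of $\zeta$ lies in $|k|\le1$ and that of $v$ lies in $\mathcal B$. On the left of \eqref{eq:tested} we may therefore replace $u$ by $w$. So the left side is at most $C\sqrt{Z_j}$. On the right we use
\[
(u\cdot\nabla)\zeta=u_1\partial_x\zeta+h^{-1}u_2(\partial_y\zeta+\delta\zeta^\perp)+u_3\partial_z\zeta .
\]
The derivative $\partial_x\zeta_2$ produces $\int\Theta\mathcal R\,dt$. Every other term contains a derivative of $\omega$ or a factor $\delta$, and is bounded by $C(\kappa+\epsilon)\int\Theta N^2dt$. With \eqref{eq:lowerstress} we find
\[
\big(c-C(\kappa+\epsilon)\big)\int\Theta N^2\,dt\le C\sqrt{Z_j}+CZ_j .
\]
It remains to choose $\kappa$ and $\epsilon$ small.
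\end{proof}

From now on $\kappa$ is fixed. We will use \eqref{eq:observe} in the form
\begin{equation}\label{eq:cases}
Y_j^2\le CZ_j\quad\text{if }Z_j\le1,\qquad\qquad Y_j\le CZ_j\quad\text{if }Z_j\ge1 .
\end{equation}
Put $\xi=|a|+|b|+\sup_x|v|$.

\begin{lemma}\label{lem:pointwise}
We have
\begin{equation}\label{eq:pointwise}
\xi+|a_0|+|b_0|\le CN,\qquad|a_1|+|b_1|\le CNM .
\end{equation}
At every point $X$ where $Z_j\le1$, we also have
\begin{equation}\label{eq:sup}
\sup_{j\le t\le j+1}\xi\le C\sqrt{Y_j}\le C .
\end{equation}
\end{lemma}

\begin{proof}
After an integration by parts in $x$, each of $a,b,a_0,b_0$ and $v(x,\cdot)$ is the convolution in $X$ of $u$ with a rapidly decaying kernel with values in $L^2(I)$. These kernels are bounded by $C\omega$. This gives the first estimate.

The functions $a_1$ and $b_1$ are convolutions of $u\otimes u$ with rapidly decaying kernels which have spectrum in $\mathcal B$. The kernels take values in $L^\infty(I)$, since $H^2(I)\subset C^1(\overline I)$. By \eqref{eq:triad}, $v\otimes v$ does not contribute. Now $u\otimes u-v\otimes v=w\otimes u+v\otimes w$, and $\omega*|v|_I^2\le C\omega*N^2\le CN^2$. The second estimate follows from the Cauchy--Schwarz inequality.

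The coefficients of $v$ are $\hat a_ke(k)$, so the same argument applies to $\partial_tv$. Thus
\[
|\partial_ta|+|\partial_tb|+\sup_x|\partial_tv|\le C(N+NM).
\]
The supremum of a function on a unit interval is at most its mean plus its variation. This gives $\sup\xi\le C(\sqrt{Y_j}+\sqrt{Y_jZ_j})$, and \eqref{eq:sup} follows from \eqref{eq:cases}.
\end{proof}

The correction to the energy suggested by \eqref{eq:q} is $\epsilon\langle ab\rangle$. We use the bounded version $\epsilon\langle\sin a\sin b\rangle$ instead. By \eqref{eq:ab},
\begin{equation}\label{eq:sinsin}
\partial_t(\sin a\sin b)=-(ab_0+ba_0)+\mathcal E,
\end{equation}
where
\[
\mathcal E=(b-\cos a\sin b)a_0+(a-\sin a\cos b)b_0+a_1\cos a\sin b+b_1\sin a\cos b .
\]
We also need to estimate the cubic term $\mathcal T=\big\langle\int_Iu_1u_2^2\,dx\big\rangle$ in the energy inequality for \eqref{eq:NSg}. For $j\ge0$, define
\[
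\su_j=\int_j^{j+1}\|u\|^2dt,\qquad\sw_j=\int_j^{j+1}\|w\|^2dt .
\]
Then $\langle Y_j\rangle=\su_j$ and $\langle Z_j\rangle=\sw_{j-1}+\sw_j+\sw_{j+1}$.

\begin{lemma}\label{lem:errors}
For $j\ge1$,
\[
\int_j^{j+1}\big(\epsilon|\langle\mathcal E\rangle|+|\gamma\mathcal T|\big)\,dt\le C\epsilon\,(\sw_{j-1}+\sw_j+\sw_{j+1}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pointwise},
\[
|\mathcal E|\le C\min(\xi^3,\xi)N+C\min(\xi,1)NM .
\]
Fix $X$. If $Z_j\ge1$, we use $|\mathcal E|\le C(N^2+NM)$, whose time integral is at most $C(Y_j+Z_j)$. If $Z_j\le1$, then \eqref{eq:sup} gives $|\mathcal E|\le C(Y_jN^2+\sqrt{Y_j}NM)$, whose time integral is at most $C(Y_j^2+Y_j\sqrt{Z_j})$. In both cases \eqref{eq:cases} yields $\int_j^{j+1}|\mathcal E|\,dt\le CZ_j$. We then take the mean in $X$.

Now suppose that $\gamma\ne0$, so that $u_2$ is bounded. Choose an even $\tilde\chi\in C_0^\infty(\mathcal B)$ equal to one on the support of $\chi$. Let $\tilde v=\tilde\chi(D)\sin v_1$, where $D=-i\nabla_X$. Then $|\tilde v|\le C$. Since $\tilde v-v_1=\tilde\chi(D)(\sin v_1-v_1)$, we also have
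\[
|\tilde v-v_1|\le C\omega*v_1^2\le CN^2 .
\]
By \eqref{eq:triad}, $\langle\tilde vv_2^2\rangle=0$ for each $x$. Hence $|\mathcal T|\le\langle\mathcal F\rangle$, where
\[
\mathcal F=\int_I|u_1u_2^2-\tilde vv_2^2|\,dx .
\]
If $Z_j\ge1$, we use $\mathcal F\le C(|u|_I^2+|v|_I^2)\le C(|w|_I^2+N^2)$. If $Z_j\le1$, then $v$ is bounded by \eqref{eq:sup}, and hence so is $w_2$. Therefore
\[
|u_1u_2^2-v_1v_2^2|\le C(|v|^2|w|+|w|^2)\le C(|v|^4+|w|^2),
\]
and $\mathcal F\le C(Y_j^2+|w|_I^2+Y_jN^2)$. In both cases \eqref{eq:cases} gives
\[
\int_j^{j+1}\mathcal F\,dt\le CZ_j+C\int_j^{j+1}|w|_I^2\,dt .
\]
We take the mean in $X$ and use $|\gamma|\le\epsilon$.
\end{proof}

\subsection{Equal thresholds}
We begin with the general relations.

\begin{proof}[Proof of Proposition~\ref{prop:general}]
{\it Instability above $R_T$.} We use the positivity argument of \cite{Yu1}. Here $\gamma=0$, so $\Lambda=2\Omega/R>0$. Fix a critical $\beta$ and let $\sigma\ge0$. With Dirichlet conditions, $(\mathcal D+\sigma)^{-1}$ preserves positivity.

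The inverse of $(\mathcal D+\sigma)\mathcal D$ with clamped conditions also preserves positivity. Indeed, suppose that $(\mathcal D+\sigma)\mathcal Df\ge0$. By the maximum principle, $\{\mathcal Df\ge0\}$ is an interval. Outside this interval, $\mathcal Df<0$ and the vanishing Cauchy data at the walls give $f\ge0$. Inside it, $f\ge0$ follows from the maximum principle.

Thus \eqref{eq:ode} reads $f_1=R^2K_\sigma f_1$, with $K_\sigma$ compact and positivity preserving. Its spectral radius is continuous in $\sigma$, is at least $R_T^{-2}$ at $\sigma=0$, and tends to zero as $\sigma\to\infty$. For $R>R_T$ it equals $R^{-2}$ at some $\sigma>0$. By the Krein--Rutman theorem it is then an eigenvalue, so there is a growing mode.

A growing mode implies Lyapunov instability in $L^2$, by the linearization principle \cite{Sa,Yu2}. This also applies within the axisymmetric class. We conclude that $\underline R_G\le R_L\le R_T$ and $\overline R_G\le R_T$.

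{\it The energy threshold.} The inequality $R_E\le\underline R_G$ follows from \eqref{eq:energy}. Suppose that $R_E=R_T$, and let $u$ be a real stationary axisymmetric mode at $R_T$. The energy form is non-negative and vanishes on $u$. So $u$ is annihilated by the symmetric part of the linearized operator, and therefore also by its antisymmetric part. Testing against axisymmetric azimuthal fields gives
\[
(2\rho-2+h^{-2})u_1=0 .
\]
Since $\delta>0$, this forces $u_1=0$, and then $u=0$ by \eqref{eq:ode}. This is a contradiction.
\end{proof}

The converse inequalities rest on the next estimate.

\begin{proposition}\label{prop:key}
For small $\epsilon$ and all integers $0\le i<n$,
\begin{equation}\label{eq:key}
\su_n+\sum_{i<j<n}\big(\min(\su_j,\su_j^2)+(R_*-R)_+\su_j\big)
\le C_1\su_i+C_1(R-R_*)_+\sum_{i<j<n}\su_j ,
\end{equation}
where $C_1$ is an absolute constant.
\end{proposition}

\begin{proof}
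Choose $s\in(i,i+1)$ such that the energy inequality holds from $s$ and $\|u(s)\|^2\le\su_i$. For $t\ge s$, put
\[
E(t)=\tfrac12\|u(s)\|^2-\int_s^t\big(\|\nabla u\|^2+R\langle\mathcal Mu,u\rangle-\gamma\mathcal T\big)\,dt' .
\]
This function is absolutely continuous, and $E\ge\frac12\|u\|^2$. Moreover $E'\le C\|u\|^2\le CE$. Define
\[
F=E+\epsilon\langle\sin a\sin b\rangle .
\]
Since $|\langle\sin a\sin b\rangle|\le C\|u\|^2$, we have $\frac12E\le F\le2E$. By \eqref{eq:q} and \eqref{eq:sinsin},
\[
F'=-q(u)+\epsilon\langle\mathcal E\rangle+\gamma\mathcal T .
\]
Proposition~\ref{prop:linear} and Lemma~\ref{lem:errors} therefore give, for $j>i$,
\begin{multline*}
F(j+1)-F(j)+c\,\sw_j+c(R_*-R)_+\su_j\\
\le C(R-R_*)_+\su_j+C\epsilon(\sw_{j-1}+\sw_j+\sw_{j+1}).
\end{multline*}
We sum over $i<j<n$. From $E'\le CE$ and the boundedness of $\Pi$,
\[
F(i+1)+\sw_i\le C\su_i,\qquad\sw_n\le C\su_n\le CF(n).
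\]
For small $\epsilon$, the terms $C\epsilon\sw_j$ with $i<j\le n$ are absorbed on the left. We obtain
\[
\su_n+\sum_{j=i}^n\sw_j+(R_*-R)_+\sum_{i<j<n}\su_j\le C\su_i+C(R-R_*)_+\sum_{i<j<n}\su_j .
\]
Finally, the mean of \eqref{eq:observe} and Jensen's inequality give
\[
\min(\su_j,\su_j^2)\le C(\sw_{j-1}+\sw_j+\sw_{j+1}).
\]
This proves \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rates}]
We prove \eqref{eq:rate1} and \eqref{eq:rate2}, with $R_*$ in place of $R_T$, for every solution considered in this section. Under Assumption~\ref{ass:main} we have $\gamma=0$ and $R_*=R_T$, so both theorems follow with the help of Proposition~\ref{prop:general}.

The energy inequality gives $\|u(t)\|^2\le C\|u(0)\|^2$ for $t\le3$. It also gives $\|u(t)\|^2\le C\su_n$ for $n+1\le t\le n+2$. So it suffices to estimate $\su_n$ in terms of $\su_0$, for $n\ge2$; the bound for $3\le t$ then follows.

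{\it The case $R\le R_*$.} Put $\Psi(\su)=\min(\su,\su^2)+(R_*-R)\su$ and
\[
T_i=\su_n+\sum_{i\le j<n}\Psi(\su_j),\qquad1\le i\le n .
\]
By \eqref{eq:key}, $T_{i+1}\le C_1\su_i$ for $0\le i<n$. Hence
\begin{equation}\label{eq:landau}
T_i\ge T_{i+1}+c\,\Psi(T_{i+1}),\qquad T_1\le C_1\su_0,\qquad T_n=\su_n .
\end{equation}
The linear term in $\Psi$ gives $\su_n\le C(1+c(R_*-R))^{-n}\su_0$, which proves \eqref{eq:rate1}.

Let $n'=\lceil n/2\rceil$. If $T_{n'}\ge1$, then $T_i\ge(1+c)T_{i+1}$ for $i<n'$, so $\su_n\le Ce^{-cn}\su_0$. If $T_{n'}<1$ and $\su_n>0$, then $T_{i+1}^{-1}-T_i^{-1}\ge c/(1+c)$ for $n'\le i<n$, so $\su_n\le C/n$. This proves \eqref{eq:rate2}.

{\it The case $R>R_*$.} Put $\su_*=2C_1(R-R_*)$, and assume that $\su_*\le1$. For $\su_j\ge\su_*$ we have
\[
C_1(R-R_*)\su_j\le\tfrac12\min(\su_j,\su_j^2).
\]
If $\su_i\le\su_*$ for some $i\le n$, take the largest such $i$. Either $i=n$, or \eqref{eq:key} gives $\su_n\le C_1\su_*$. In both cases $\su_n\le C(R-R_*)$. If there is no such $i$, the last sum in \eqref{eq:key} can be absorbed for every $i<n$. Then \eqref{eq:landau} holds with $\Psi(\su)=\min(\su,\su^2)$ and different constants, and we conclude as before.
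\end{proof}

\subsection{Taylor vortices}

\begin{proof}[Proof of Corollary~\ref{cor:vortices}]
In this proof the constants may depend on $\eta$ and $\mu$. Let $\sigma$ be an eigenvalue of the linearized evolution at $R=R_T$, with eigenvector $f\in V_k$. Then
\[
q_{R_T,k}(f)=-\re\sigma\,(f,f+S_kf)_I .
\]
By Proposition~\ref{prop:linear}, $\re\sigma<0$ unless $\alpha=0$, $|\beta|\in\mathcal J$ and $f\in\mathbb Ce$. In particular $\beta_c\in\mathcal J$ and $R(\beta_c)=R_T$. The only multiples of $\beta_c$ in $\pm\mathcal J$ are $\pm\beta_c$. Thus the only eigenvalue in the closed right half-plane is $0$, with one eigenvector for each of $k=(0,\pm\beta_c)$. It is semisimple, since $(e,e^*)_I=1$. Its derivative with respect to $R$ is
\[
\sigma_1=-m_k(e,e^*)=d_k(e,e^*)/R_T>0 ,
\]
because $e^*=e+O(\epsilon)$.

We use the equivariant centre manifold theorem in the following form \cite{ChIo,HaIo}. For $R$ near $R_T$, a fixed $H^2$ neighbourhood of $0$ contains a locally invariant two-dimensional manifold of axisymmetric fields. Every solution which stays in this neighbourhood for large times is asymptotic to a solution on the manifold. Because of axial translations and reflections, the flow on the manifold has the form
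\[
\dot{\mathcal A}=\mathcal A\,G(|\mathcal A|^2,R),\qquad
G=\sigma_1(R-R_T)-\sigma_2|\mathcal A|^2+O\big((R-R_T)^2+|\mathcal A|^4\big).
\]
Here $\mathcal A\in\mathbb C$, $G$ is real, and axial translations rotate the phase of $\mathcal A$.

We claim that $\sigma_2>0$. At $R=R_T$, small solutions on the manifold remain small by \eqref{eq:rate1}, and satisfy $|\mathcal A|^2\le C/t$ for large $t$ by \eqref{eq:rate2}. But $\frac d{dt}|\mathcal A|^{-2}=2\sigma_2+o(1)$, which proves the claim. Hence, for small $R-R_T>0$, there is exactly one small circle of non-zero equilibria. Every solution on the manifold near $0$ converges to $0$ or to a point of this circle.

Now let $u$ be any solution. By \eqref{eq:rate2} and \eqref{eq:energy}, every sufficiently late unit interval contains a time from which the energy inequality holds and at which $\|\nabla u\|^2\le C(R-R_T)$. Local existence for small $H^1$ data, weak-strong uniqueness and parabolic smoothing show that $u$ is regular for large $t$, with $\|u(t)\|_{H^2}^2\le C(R-R_T)$. So $u$ stays in the neighbourhood above, and the corollary follows.
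\end{proof}

\subsection{Axisymmetric disturbances}

\begin{proof}[Proof of Theorem~\ref{thm:axi}]
By Proposition~\ref{prop:general}, we need only treat $R\le R_T$. Since the fluid stays away from the axis, axisymmetric solutions of \eqref{eq:NS} are unique and smooth for $t>0$, as in two dimensions. Put
\[
\lambda=\sqrt{\frac{1-\rho}\rho},\qquad\tilde R=2R\sqrt{\rho(1-\rho)},\qquad\gamma=\frac{\delta(1-2\rho)}\rho,\qquad\tilde u=(u_1,u_2/\lambda,u_3).
\]
Then
\[
\frac{R(1-\rho)}\lambda=\frac{\tilde R}2,\qquad
R\lambda(\rho-1+h^{-2})=\tilde R\big(-\tfrac12+h^{-2}+\gamma U\big),\qquad
\frac{\lambda^2-1}r=\frac\gamma h .
\]
These identities show that $\tilde u$ solves \eqref{eq:NSg} with parameters $p=(\delta,\frac12,\gamma)$ and Reynolds number $\tilde R$. The same substitution identifies the stationary linear modes. So $R\le R_T$ is equivalent to $\tilde R\le R_*$.

Since $\Omega_1-\Omega_2\ge2B/\bar r^3$ and $\Omega(\bar r)\ge\Omega_2$, we have
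\[
\max(\delta,|\gamma|)\le\frac\delta\rho=\frac B{\bar r^3\Omega(\bar r)}\le\frac{1-\mu}{2\mu}.
\]
Thus $\epsilon$ is small when $\epsilon_1$ is small, whatever the value of $\rho$.

It remains to bound $\tilde u_2$. The angular momentum $\Gamma=r^2\Omega+ru_2$ satisfies
\[
\partial_t\Gamma+\big((u_1+2/r)e_r+u_3e_z\big)\cdot\nabla\Gamma=\Delta\Gamma ,
\]
and the drift is divergence free. The wall values of $\Gamma$ are constants $\Gamma_-<\Gamma_+$ with $\Gamma_+-\Gamma_-=R(1-\rho)\bar r$, and $r^2\Omega$ lies between them. The functions $(\Gamma-\Gamma_+)_+$ and $(\Gamma_--\Gamma)_+$ are subsolutions. They vanish on the walls and are initially bounded by $|ru_2|$.

Nash's $L^2$--$L^\infty$ estimate \cite{Na}, whose proof is unaffected by a divergence free drift, bounds them by $C't^{-3/4}\|u(0)\|$. Here $C'$ depends on the domain. Consequently,
\[
h|\tilde u_2|\le\tilde R/2+C''t^{-3/4}\|u(0)\|,
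\]
with $C''$ independent of $u$. Hence $|\tilde u_2|\le2R_0$ for $t\ge t_0$, where $t_0=1$ is allowed if $\|u(0)\|$ is small.

From time $t_0$ on, $\tilde u$ satisfies the hypotheses of this section, and therefore \eqref{eq:rate1} and \eqref{eq:rate2} with $\tilde R$ and $R_*$ in place of $R$ and $R_T$. On $[0,t_0]$ we use \eqref{eq:energy}. This gives both Lyapunov stability and convergence to zero.
\end{proof}

\end{document}
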